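\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\pen}[1]{\langle #1\rangle}

\begin{document}
\title[Topological determinacy in the nice dimensions]{Topological finite determinacy of smooth map germs in the nice dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the smooth germs $(\RR^n,0)\to(\RR^p,0)$ whose topological right-left type is determined by a finite jet, for every pair $(n,p)$ in Mather's nice dimensions. They are exactly the germs whose smooth type is determined by their Taylor series, so they are described by an infinitesimal condition. This extends the qualitative form of the theorem of Kuiper, Kuo, Bochnak and \L ojasiewicz from functions to mappings. In the nice dimensions it lowers the differentiability in Brodersen's characterization of finite $C^l$-determinacy from $l\geq p+1$ to $l=0$.
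\end{abstract}
\maketitle

\section{Introduction}

N.~Kuiper~\cite{Kui} and T.-C.~Kuo~\cite{Kuo} proved that a smooth function germ whose gradient is bounded below by a power of $|x|$ is determined, up to homeomorphism, by a finite jet. J.~Bochnak and S.~\L ojasiewicz~\cite{BL} proved the converse. For mappings under right-left equivalence, R.~Thom~\cite{Th}, A.~Varchenko~\cite{Va} and A.~du~Plessis~\cite{Pl} showed that topological finite determinacy holds outside a set of infinite codimension. Their conditions are sufficient ones, and leave open the problem of saying exactly which germs have this property. We refer to~\cite{Wa1} for this circle of questions.

For equivalences of high differentiability the answer is known. Two germs $f,g:(\RR^n,0)\to(\RR^p,0)$ are {\em $C^l$-equivalent} if $g=\psi\circ f\circ\phi$ for germs of $C^l$-diffeomorphisms $\phi,\psi$ fixing the origin. For $l=0$ these are homeomorphisms and we say {\em topologically equivalent}. A smooth (that is, $C^\infty$) germ $f$ is {\em finitely $C^l$-determined} if, for some $r$, it is $C^l$-equivalent to every smooth germ with the same $r$-jet. It is {\em infinitely determined} if it is $C^\infty$-equivalent to every smooth germ with the same Taylor series. It is {\em stable off the origin} if it has a representative on a neighbourhood $U$ of $0$ whose multigerm at every finite subset of $U\setminus\{0\}$ is infinitesimally stable. Following conjectures and partial results of L.~Wilson~\cite{Wi}, H.~Brodersen proved the next theorem, which we state in Mather's notation.

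\begin{theo}[Brodersen~\cite{Br}]
\label{brodersen}
For a smooth germ $f:(\RR^n,0)\to(\RR^p,0)$ and an integer $l\geq p+1$, the following are equivalent:
\begin{enumerate}
\item $f$ is finitely $C^l$-determined.
\item $f$ is infinitely determined.
\item $\mm_n^\infty\theta(f)\subset tf(\mm_n\theta(n))+\omega f(\mm_p\theta(p))$.
\item Every smooth germ with the same Taylor series as $f$ is stable off the origin.
\end{enumerate}
\end{theo}

The $C^1$ problem was studied by du~Plessis and C.~T.~C.~Wall~\cite{PW}. For homeomorphisms, the closest results we know are the criterion of Brodersen and O.~Skutlaberg~\cite{BS} for jets from the plane to the plane, and T.~Nishimura's theorem~\cite{Ni} that germs which are topologically determined by their Taylor series are cone-like. We prove here that Theorem~\ref{brodersen} holds for $l=0$ whenever $(n,p)$ is in the nice dimensions. The germ need not be analytic or of finite singularity type, and its corank is arbitrary.

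The difficulty is that homeomorphisms do not preserve stability: $t\mapsto t^3$ is topologically equivalent to the identity. We show that every unstable multigerm has arbitrarily small perturbations with a topological feature which a generic polynomial germ does not have on a small punctured ball. As in~\cite{BL}, such perturbations are then inserted along a sequence converging to the origin. The use of topological invariants of stable germs to force transversality goes back to the work of R.~May~\cite{May} and J.~Damon~\cite{Da2,Da3} on topological stability, and for $n\leq p$ we rely on Damon's topological classification of stable germs. Most of our work concerns singularities whose codimension is too large for them to occur in a stable germ at all.

The paper is organized as follows. Section~2 collects facts about stable germs. In Section~3 we define plain mappings, show that a generic realization of any jet is plain off the origin, and state a proposition saying that instability allows one to destroy plainness. Section~4 contains the Main Theorem and deduces it from this proposition, whose proof occupies Section~5.

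\section{Stable germs in the nice dimensions}

Put $k:=p-n$. From now on $(n,p)$ is in the nice dimensions. This means $n<6k+8$ if $k\geq4$, $n<6k+9$ if $0\leq k\leq3$, $p<8$ if $k=-1$, $p<6$ if $k=-2$, and $p<7$ if $k\leq-3$.

The {\em type} of a smooth mapping $h$ at a point $x$ is the contact class of the germ of $h-h(x)$. We attach to it the following upper semicontinuous numbers:
\begin{itemize}
\item the corank $d:=\min(n,p)-\mathrm{rank}\,dh_x$;
\item the codimension $c$ of its contact orbit in the fibre of a jet bundle of high order, which is $\infty$ if the germ is not finitely contact determined;
\item the target dimension $\kappa$ of a minimal stable germ of this type. It is $0$ for submersions and $c+k$ otherwise.
\end{itemize}
For a multigerm, $\kappa$ is the sum of the values at its points. If $n\leq p$, a type with $c<\infty$ is the same as a finite local algebra $Q$, of embedding dimension $d$. Writing $\delta:=\dim Q$ and $e:=\dim\mathrm{Der}(Q)$, we have
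\begin{equation}
\label{codim}
c=k(\delta-1)+e,\qquad \kappa=k\delta+e.
\end{equation}
The ideals of $\RR[[w_1,\dots,w_d]]$ with quotient isomorphic to $Q$ form an orbit of dimension $d(\delta-1)-e$. The values of $e$ quoted below are obtained from this formula.

A type $Q$, represented by $h$ at $x$ with $h(x)=0$, {\em deforms to} $(Q_1,\dots,Q_s)$ if near $x$ the mapping $h$ is a $C^\infty$ limit of mappings having $s$ distinct zeros of these types which tend to $x$. When $n\leq p$, flat families provide deformations. Indeed, let finite subschemes $B_t$ converge to a subscheme $B$ of the fibre of $h$. Write $h=\sum a_ig_i$, where the $g_i$ are polynomial generators of the ideal of $B$, and extend the $g_i$ to the ideals of the $B_t$. We obtain mappings $h_t\to h$ vanishing on $B_t$.

We use the following results of J.~Mather~\cite{Ma}; see also~\cite{MN}.
\begin{enumerate}[(M1)]
\item The condition $c>n$ defines a closed semialgebraic set $E$ of $(p+1)$-jets, of codimension greater than $n$. Its complement consists of finitely many types. We say that a germ lies in $E$ if its jet does.
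\item A multigerm is stable if and only if its multijet extension is transverse to its contact orbit. It is then equivalent to $F\times\id_{\RR^{p-\kappa}}$, with $F$ polynomial. Near a stable point $x$, the equality $c(y)=c(x)$ holds only if $y$ and $x$ have the same type, and every type to which the type of $x$ deforms occurs.
\item A multigerm with $\kappa<\infty$ is the pull-back of the minimal stable multigerm $F$ with the same types by a germ $\gamma:(\RR^p,0)\to(\RR^\kappa,0)$ transverse to $F$. The nearby tuples which lie in one fibre and have these types are parametrized by $\gamma^{-1}(0)$. The multigerm at such a tuple is stable if and only if $\gamma$ is a submersion at the corresponding point.
\item If $n\leq p$, $d\geq3$ and $c<n$, then $\delta\leq6$.
\end{enumerate}
For $n\leq p$ and $d=2$ we have $e\geq\delta$, because the curvilinear ideals are dense in the punctual Hilbert scheme of the plane, which has dimension $\delta-1$~\cite{Bri}. By~(\ref{codim}), in this case $c<n$ implies $\delta\leq7$.

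\medskip
\noindent\textbf{Pencils of conics.} There are thirteen orbits of real pencils of ternary quadratic forms~\cite{Le}:
\[
\begin{array}{c|l}
\text{codimension}&\text{pencils}\\ \hline
0&\text{three generic orbits (the discriminant has simple roots)}\\
1&\pen{x^2\pm y^2,yz}\ \text{(tangent)}\\
2&\pen{xy,xz+y^2}\ \text{(osculating)},\quad\pen{z^2,x^2\pm y^2}\ \text{(bitangent)}\\
3&\pen{x^2,xz+y^2}\\
4&\pen{x^2,y^2},\quad\pen{xy,xz},\quad\pen{x^2-y^2,xy}\\
5&\pen{x^2,xy}
\end{array}
\]
Tangent pencils are limits of generic ones. The families
\begin{gather*}
\pen{x(y+tz),xz+y^2},\quad\pen{z^2+tx^2,xy},\quad\pen{x^2+txy,xz+y^2},\\
\pen{x^2,y^2+txz},\quad\pen{x^2,xy+ty^2}
\end{gather*}
also lower the codimension by exactly one when $t\neq0$. This accounts for all non-generic orbits except $\pen{z^2,x^2+y^2}$, $\pen{xy,xz}$ and $\pen{x^2-y^2,xy}$. Transversal slices to the last two are given by the matrices
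\[
\begin{pmatrix}0&\lambda&\mu\\ \lambda&L_1&0\\ \mu&0&L_2\end{pmatrix},\qquad
\begin{pmatrix}\lambda&\mu&\re(a\bar\zeta)\\ \mu&-\lambda&\mathrm{Im}(a\bar\zeta)\\ \re(a\bar\zeta)&\mathrm{Im}(a\bar\zeta)&\re(b\bar\zeta)\end{pmatrix}.
\]
Here $\zeta=\lambda+i\mu$ parametrizes the pencil, $L_1,L_2$ are linear forms in $\lambda,\mu$, and $a,b\in\CC$. The discriminants are respectively
\begin{equation}
\label{slices}
-L_1\mu^2-L_2\lambda^2\qquad\text{and}\qquad\re(a^2\bar\zeta^3)-|\zeta|^2\re(b\bar\zeta).
\end{equation}
Both run through all small binary cubics, and near the origin these pencils have no member of rank one. Taking a triple root, we see that both orbits lie in the closure of the osculating one.

\medskip
If $n>p$, the singular types outside $E$ are real forms of simple hypersurface singularities and, for $n=p+1$, of the space curves $S_5,S_6,S_7,T_7,U_7$~\cite{Ma,Gi}. The subscript is $\kappa$. A space curve with generic pencil of quadratic parts is an $S_5$. One with tangent pencil and $c<\infty$ is an $S_\mu=(x^2\pm y^2\pm z^{\mu-3},yz)$ with $\mu\geq6$. Bitangent and osculating pencils with general higher terms give $T_7$ and $U_7$.

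\begin{lema}
\label{chain}
Let $n>p$. Every real form of $A_\mu$, $D_\mu$, $E_6$, $E_7$, $S_\mu$, $T_7$ or $U_7$ deforms to a type for which $\kappa$ is smaller by exactly one.
\end{lema}
\begin{proof}
To $x^{\mu+1}$, $x^2y\pm y^{\mu-1}$, $x^3\pm y^4$ and $x^3+xy^3$ add respectively $tx^\mu$, $ty^{\mu-2}$, $tx^2y$ and $ty^4$. For $S_\mu$ with $\mu\geq6$ add $tz^{\mu-4}$ to the first equation. A generic real pencil contains a pair of real lines, so $S_5$ can be written $(q,xy)$, and $(q+tx,xy)$ is a $D_4$. The first two families of pencils above deform $U_7$ and one real form of $T_7$ to $S_6$. The other form of $T_7$ is the member $t=0$ of
\[(x^2+y^3-3yz^2+3txy,\ y^2+z^2-tx).\]
For $t\neq0$, eliminating $x$ gives $4y^3+(y^2+z^2)^2/t^2$, which is an $E_6$.
\end{proof}

\begin{theo}
\label{damon}
Topologically equivalent stable germs $(\RR^n,0)\to(\RR^p,0)$ have the same $c$ and $\kappa$. If $n\leq p$, their complexified local algebras are isomorphic.
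\end{theo}
\begin{proof}
For $n\leq p$ this is Damon's theorem~\cite{Da1,Da2}. The case $n>p$ is the subject of~\cite{Da3}. We give a short proof of what we need, by a parity argument like that of~\cite{Wa2}.

Let $G,G'$ be topologically equivalent polynomial stable germs, with target homeomorphism $\psi$. For small balls $B'\subset B$ and sufficiently small $y$, the inclusion $G^{-1}(y)\cap B'\subset G^{-1}(y)\cap B$ is a homotopy equivalence, and the same holds for $G'$. Interlacing balls for $G$ and $G'$, we see that their real Milnor fibres over $y$ and $\psi(y)$ have the same homology. Choose $y$ so that $y$ and $\psi(y)$ avoid the complex discriminants. The Euler characteristics of the real and complex Milnor fibres then agree modulo $2$. The Milnor number equals $\kappa$, as these singularities are quasihomogeneous~\cite{Gr}. Hence $\kappa(G)\equiv\kappa(G')$ modulo $2$.

Now take an equivalent pair with $\kappa(G)=i<\kappa(G')$ and $i$ minimal. By Lemma~\ref{chain} and (M2), $G'$ has points with $\kappa=i+1$ arbitrarily near $0$. They correspond to points of $G$ with $\kappa\leq i$, hence with $\kappa=i$ by minimality. This contradicts the congruence.
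\end{proof}

\section{Plain mappings}

Let $U\subset\RR^n$ be open and let $h:U\to\RR^p$ be smooth. Denote by $D^s(h)\subset U^s$ the set of tuples of $s$ distinct points with the same image. If the germ of $h$ at $x$ is topologically equivalent to a stable germ $G$, put $c^0(x):=c(G)$. By Theorem~\ref{damon} this is well defined, and $c^0(x)=c(x)$ when $h$ is stable at $x$. A {\em level} of $D^s(h)$ is a level set of $(x_1,\dots,x_s)\mapsto(c^0(x_1),\dots,c^0(x_s))$.

\begin{definition}
The mapping $h$ is {\em plain} if:
\begin{enumerate}[(P1)]
\item Its multigerm at any finite subset of a fibre is topologically equivalent to a stable multigerm with $\kappa<p$.
\item For $s\leq p+8$, no level of $D^s(h)$ has a non-empty compact open subset.
\end{enumerate}
\end{definition}

Plainness is preserved by topological equivalence and by restriction to open subsets. By (M2), condition (P1) makes each multigerm topologically a product with the identity of a line. The next lemma is a simple form of the genericity results of~\cite{Th,Va,Fu}.

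\begin{lema}
\label{generic}
Every $r$-jet has a polynomial realization which is plain on a punctured neighbourhood of $0$. Every analytic germ has the same Taylor series as a smooth germ which is plain on a punctured neighbourhood of $0$.
\end{lema}
\begin{proof}
In the first case let $f_0$ be the Taylor polynomial and $\rho=|x|^{2r+2}$. In the second let $f_0$ be the analytic germ and $\rho=\exp(-1/|x|^2)$. On a small punctured ball consider $g=f_0+\rho P$, where $P$ is a polynomial mapping of large fixed degree. Varying $P$ prescribes arbitrary $(p+1)$-jets at any $p+1$ distinct points. By Sard's theorem, (M1) and (M2), for almost every $P$ all multigerms of $g$ on the punctured ball are stable.

For $s\leq p+8$ there are finitely many levels of $D^s(g)$. They are semialgebraic in the first case, and definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$~\cite{DM} in the second. So they have finitely many connected components. Shrink the punctured ball until no compact component consists of tuples of its points. Then (P2) holds. A stable multigerm with $\kappa=p$ gives, after its submersive points are discarded, an isolated point of a level with $s\leq p$. So there is no such multigerm, and (P1) holds.
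\end{proof}

\begin{prop}
\label{disrupt}
Let $h:U\to\RR^p$ be unstable at a finite set $S$, and let $K\subset U$ be a compact neighbourhood of $S$. There are smooth mappings $u$ supported in $K$, arbitrarily small in the $C^\infty$ topology, such that $h+u$ is not plain.
\end{prop}

We prove this in Section~5.

\section{The main result}

\noindent\textbf{Main Theorem.} {\em Let $(n,p)$ be in the nice dimensions and let $f:(\RR^n,0)\to(\RR^p,0)$ be a smooth germ. The following are equivalent:
\begin{enumerate}
\item $f$ is finitely $C^0$-determined.
\item $f$ is finitely $C^l$-determined for every finite $l$.
\item $f$ is infinitely determined.
\item $\mm_n^\infty\theta(f)\subset tf(\mm_n\theta(n))+\omega f(\mm_p\theta(p))$.
\item Every smooth germ with the same Taylor series as $f$ is stable off the origin.
\end{enumerate}
If $f$ is analytic, they are also equivalent to:
\begin{enumerate}
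\item[(6)] Every smooth germ with the same Taylor series as $f$ is topologically equivalent to $f$.
\end{enumerate}}

\medskip
In particular, finite topological, bi-Lipschitz and $C^1$ determinacy coincide in the nice dimensions. The theorem does not compute the order of determinacy, and we make no claim outside the nice dimensions, where topological and smooth stability differ.

\begin{proof}[Proof of the Main Theorem]
Conditions (2)--(5) are equivalent by Theorem~\ref{brodersen}, and (2)$\Rightarrow$(1)$\Rightarrow$(6) is obvious. Assume either (1), or (6) with $f$ analytic. By Lemma~\ref{generic}, every germ with the Taylor series of $f$ is topologically equivalent to a germ which is plain on a punctured neighbourhood of $0$. Hence every such germ is itself plain on a punctured neighbourhood of $0$.

Suppose that one of them, $f'$, is not stable off the origin. There are then pairwise disjoint open annuli $U_i$ shrinking to $0$, and finite sets $S_i\subset U_i$ at which $f'$ is unstable. Proposition~\ref{disrupt} gives $u_i$ compactly supported in $U_i$, of $C^i$ norm at most $2^{-i}$, such that $f'+u_i$ is not plain on $U_i$. The sum $u=\sum u_i$ is smooth and flat at $0$. So $f'+u$ has the Taylor series of $f$ and is not plain on any punctured neighbourhood of $0$. This contradiction proves (5).
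\end{proof}

\section{Perturbation of unstable germs}

We first need a lemma on real algebras. A finite local $\RR$-algebra is {\em cleavable} if it is a flat limit of algebras with at least two maximal ideals, all with residue field $\RR$. Limits of cleavable algebras are cleavable.

\begin{lema}
\label{cleave}
Let $(B,\mm)$ be a local algebra with residue field $\RR$, length $b\geq2$ and embedding dimension $d$. If $d\leq2$ or $b\leq7$, then $B$ is cleavable.
\end{lema}
\begin{proof}
If $d\leq2$, a stable germ with algebra $B$ has fibres with $b$ distinct real points arbitrarily near the origin, by a theorem of Damon and A.~Galligo~\cite{DG}. So let $d\geq3$.

Call $B$ {\em split} if $\mm$ has generators $x_1,\dots,x_{d-1},z$ with $zx_i=0$ for all $i$. Its ideal is then $(zx_i)_i+I'+(z^\nu-\sigma(x))$, where $\nu\geq2$, $I'\subset\RR[x]$ and $x_i\sigma\in I'$. Replacing $z^\nu$ by $z^{\nu-1}(z-t)$ gives algebras of constant length $\dim\RR[x]/I'+\nu-1$, supported at two real points. (This is a ray family in the sense of~\cite{CJN}.) So split algebras are cleavable. We now go through the Hilbert functions.

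\textsc{Case 1} ($\dim\mm^2/\mm^3\leq1$). Choose a generator $z$ with $\mm^2=(z^2)$ and write $zx_i=z^2u_i$. The generators $x_i-zu_i,z$ show that $B$ is split.

\textsc{Case 2} ($(1,3,2,1)$). The cubic form dual to $\mm^3$ has one or two independent first derivatives. If it has two, there are generators $x,y,z$ such that $z\mm\subset\mm^3$ and the pairing $\mm^2/\mm^3\times\pen{x,y}\to\mm^3$ is perfect. Subtracting an element of $\mm^2$ from $z$ splits $B$. If it has one, the inverse system is spanned by $\ell^3+q$, $\ell^2$, $q'$ and the forms of degree at most one, where $q,q'$ are quadratic. We may take $q'$ general and complete squares so that it does not involve $\ell$. In the dual generators $zx,zy\in\mm^3=(z^3)$, and subtracting multiples of $z^2$ from $x$ and $y$ splits $B$.

\textsc{Case 3} ($(1,3,2)$ or $(1,4,2)$). The multiplication is a pencil of quadratic forms, whose discriminant $P$ may be assumed to have simple roots. A real root gives a common orthogonal summand of dimension one, and $B$ is split. Otherwise $d=4$, and the real pencil is determined by the four non-real roots.

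Choose distinct real numbers $a_1,\dots,a_7$ and write $P(\lambda)/\prod(\lambda-a_i)=\sum c_i/(\lambda-a_i)$. On the algebra $\RR^7$ consider the functionals $\alpha(\varphi)=\sum c_i\varphi_i$ and $\beta(\varphi)=\sum c_ia_i\varphi_i$. They vanish on $1$ and, after complexification, on $\varphi_r=(1/(r-a_i))_i$ for each root $r$ of $P$. Hence they vanish on $\varphi_r\varphi_{r'}$ for $r\neq r'$. Moreover $\alpha(\varphi_r^2)\neq0$ and $\beta(\varphi_r^2)=r\alpha(\varphi_r^2)$. So the graded algebra of the filtration $\RR\subset\ker\alpha\cap\ker\beta\subset\RR^7$ is $B$, which is therefore a flat limit of $\RR^7$.

\textsc{Case 4} ($(1,3,3)$). We may assume that $B$ is the quotient by the socle of the complete intersection of a general net of conics. The real discriminant cubic has a component which is not null-homotopic in $\RR\PP^2$. Along it a form of rank two is carried to its negative, so the net contains $q_3=xz$ in suitable coordinates. Complete this to a basis $q_1,q_2,q_3$ with $q_2(0,1,0)=0$.

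For $t\neq0$ the surface $q_1+tz=0$ is smooth at the origin. On it $q_2$ and $q_3$ have orders at least $2$ and $3$, and their terms of these degrees are both divisible by $x$. So their intersection number is at least $7$. Choose a subscheme of length $7$ of this intersection, supported at the origin. It is cleavable by the case $d\leq2$. It tends to $B$, which is the only quotient of length $7$ of the complete intersection.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{disrupt}]
We may assume that $S$ lies in one fibre. Suppose that $h+u$ is plain for all $u$ in an open neighbourhood of $0$ in the space of smooth mappings supported in $K$. Call the restrictions of these mappings to the interior of $K$ {\em admissible}. We will show that all their multigerms are stable, contrary to the hypothesis.

From now on $h$ denotes any admissible mapping. If $h_i\to h$ in the $C^\infty$ topology near a compact set, then for large $i$ the mapping $h_i$ agrees with an admissible one on a fixed neighbourhood of that set, by means of a cut-off function. We use this without further mention.

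\medskip
\textbf{Step 1}: {\em a multigerm of $h$ at points $x_1,\dots,x_s$ outside $E$ is stable and has $\kappa<p$.}

Submersive points can be discarded. We treat first $s=1$, by induction on $c$ for all admissible mappings at once, and then $s>1$. Let $\gamma$ be as in (M3). If $s=1$ and $\kappa=p$, we can perturb $\gamma$ to a diffeomorphism and get an admissible stable germ with $\kappa=p$. This contradicts (P1) and Theorem~\ref{damon}. If $s>1$, the germs at the $x_i$ are already known to be stable, and the same two statements give $\kappa<p$. So $\kappa<p$ in all cases, and $s<p$.

Suppose that $\gamma$ is not a submersion. Perturb its $2$-jet so that it has rank $\kappa-1$ at $0$, with non-degenerate intrinsic Hessian $q$ on the kernel. The kernel has dimension $p-\kappa+1\geq2$. Then $\gamma^{-1}(0)$ is diffeomorphic to the cone $\{q=0\}$, and $\gamma$ is a submersion along it off the vertex. By (M3) and the cases already treated, all points near $x_i$, except perhaps $x_i$ itself, are stable. Hence, off the vertex, the level of $D^s(h)$ with values $(c(x_1),\dots,c(x_s))$ is this cone.

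If $q$ is indefinite, the closure of the level has an isolated non-manifold point. This is impossible, since by (P1) it is locally a product with a line. If $q$ is definite, adding a suitable small constant to $\gamma$ turns the cone into a sphere along which $\gamma$ is a submersion. This contradicts (P2).

\medskip
It remains to show that no admissible germ lies in $E$. Assume that one does.

\medskip
\textbf{Step 2}: {\em a minimal germ in $E$.}

By changing terms of order greater than $p+1$ we find such a germ with $c<\infty$. Among these choose one, $h$ at $x$, of type $Q$, for which the invariants $(d,\delta,c)$ are minimal; we omit $\delta$ if $n>p$. Adding generic terms of high order, as in Lemma~\ref{generic}, we arrange that no other point near $x$ lies in $E$. All those points are stable, with $c<n$. By (P1), the germ of $h$ at $x$ is topologically equivalent to a stable germ $G=F\times\id_{\RR^j}$ with $j\geq1$. We record three consequences.

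\smallskip
(A) {\em If $Q$ deforms to $(Q_1,\dots,Q_s)$ and no $Q_i$ has the same invariants as $Q$, then $\sum\kappa(Q_i)<p<\kappa(Q)$. In particular, $\kappa$ cannot drop by exactly one.}

By semicontinuity and minimality the $Q_i$ lie outside $E$, so Step~1 applies.

\smallskip
(B) {\em Fix a set of values of $c$ or, if $n\leq p$, of complexified algebras. Let $X$ be the closure of the set of points $y\neq x$ where one of them occurs, and suppose $x\in X$. Then $x$ is not an isolated non-manifold point of $X$. If $x$ locally separates $X$, then $X$ is a topological line near $x$.}

By Theorem~\ref{damon}, $X$ is locally homeomorphic to the corresponding set for $G$. That set is $Y\times\RR^j$ with $Y$ semialgebraic, hence locally a cone. Both assertions follow.

\smallskip
(C) {\em If $Q$ deforms to a type $Q_1$ outside $E$, then $h$ has points of type $Q_1$ arbitrarily near $x$.}

Let $W$ be the closure of the orbit of $Q_1$. If (C) fails, then by (M2) there is a closed ball $\Delta$ around $x$ in which $x$ is the only point with jet in $W$. Take an admissible $h'$ close to $h$ with a point of type $Q_1$ near $x$. That point is stable and persists under perturbation, so we may assume that $h'$ avoids $E$ on $\Delta$. The points of $\Delta$ where the jet of $h'$ is in $W$ form a compact subset of the interior. Choose a type occurring there with $c$ maximal. The points of $\Delta$ of this type form a compact open subset of a level, contradicting (P2).

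\smallskip
We also note that, if $d\geq2$, there are no non-zero $v\in\RR^n$ and $\xi\in(\RR^p)^*$ with
\begin{equation}
\label{nopair}
dh_x(v)=0,\qquad\xi\circ dh_x=0,\qquad\xi\circ d^2h_x(v,\cdot)=0.
\end{equation}
Otherwise we could add to $h$ a small linear mapping which preserves these equations and makes the corank equal to $1$. The new germ would not be transverse to the jets of corank $1$, so it would be unstable. By minimality it would lie outside $E$, contradicting Step~1.

\medskip
\textbf{Step 3}: {\em the case $n>p$.}

\textsc{Case 1} ($d=1$). Here $Q$ is a hypersurface singularity in $n-p+1$ variables. By (A) and Lemma~\ref{chain} it is not of type $A_\mu$, $D_\mu$, $E_6$ or $E_7$, so $\kappa(Q)\geq8$. We deform it to one of these types with $\kappa\geq p$, contradicting (A).

If its Hessian has corank at least $3$, then $n-p\geq2$ and $p\leq6$. We deform it to a smooth cubic $zy^2+x^3+axz^2+bz^3$, and adding $tz^2$ gives $E_6$. Otherwise the Hessian has corank $2$. If the cubic part is $x^3$, adding $txy^3$ gives $E_7$. If the cubic part vanishes, we deform to a binary quartic with simple roots. If this has a real factor $x$, adding $tx^3$ gives $E_7$. If not, it is $q_1q_2$ with $q_1,q_2$ definite, and $q_2=\lambda q_1\pm y^2$ in suitable coordinates. Then $(q_1+ty)(q_2+\lambda ty)$ has two smooth branches with intersection number $4$, and is an $A_7$.

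\textsc{Case 2} ($d\geq2$, $p\leq3$). The type $Q$ deforms to a general pair of quadratic forms $(q_1,q_2)$ in $n-p+2\geq3$ variables; such a pair is $2$-determined. Either the forms have a common real zero $v\neq0$, or their pencil contains a definite form~\cite{Ca}, and hence a singular one. So, after a change of basis, there are $v\neq0$, a linear form $\ell\neq0$ and $\alpha\in\RR$ with
\[\ell(v)=0,\qquad q_2(v,\cdot)=\alpha\ell,\qquad\alpha q_1(v)=0.\]
On the hypersurface $q_1+t\ell=0$, the function $q_2$ has $v$ in the kernel of its Hessian, and its cubic term at $v$ is $-2\alpha q_1(v)/t=0$. This singularity has $d=1$ and $\kappa\geq3\geq p$, contradicting (A).

\textsc{Case 3} ($d\geq2$, $4\leq p\leq n-p+4$). All types of corank $2$ have $c\geq2(n-p+2)\geq n$. Since $Q$ deforms to one, (A) gives $d=2$. All other points near $x$ have corank at most $1$. As~(\ref{nopair}) has no solution,
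\[\{(y,[\xi]):\xi\circ dh_y=0\}\]
is a manifold of dimension $p-1$ near the circle lying over $x$. The critical set of $h$ is obtained by collapsing this circle, so it is a cone over an $S^{p-3}$-bundle over $S^1$. This bundle has dimension at least $2$ and non-zero first homology. Thus $x$ is an isolated non-manifold point of the critical set, contradicting (B).

\textsc{Case 4} ($d\geq2$, $p>n-p+4$). In the nice dimensions this forces $n=p+1$ and $p\in\{6,7\}$. If $d\geq3$, deform to three equations in four variables with general quadratic parts $q_1,q_2,q_3$. On a general hyperplane $\ell=0$ they give a net of conics with smooth discriminant. Choose the basis so that $\pen{q_2,q_3}$ is a real inflectional tangent of the discriminant, and add $t\ell$ to the first equation. The result has $d=2$, and the discriminant of its pencil has a triple root. So it has $\kappa\geq7$, contradicting (A).

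If $d=2$, then $Q$ is not an $S_\mu$, $T_7$ or $U_7$, by (A) and Lemma~\ref{chain}. Its quadratic parts are thus dependent, or span a pencil of codimension at least $2$. A dependent pair is a limit of pairs spanning pencils which contain a square. By the adjacencies in Section~2, in either case $Q$ deforms to $T_7$ or $U_7$. This again contradicts (A).

\medskip
From now on $n\leq p$. If $d=1$, replacing $w^\delta$ by $w^{\delta-1}(w-t)$ lowers $\kappa$ by exactly one, by~(\ref{codim}). So $d\geq2$.

\medskip
\textbf{Step 4}: {\em $Q$ deforms to an algebra $Q'$ with the same $d$ and $\delta$, and with $c(Q')<n$.}

Let $Q'$ be a type of $h$ occurring arbitrarily near $x$ at points $y\neq x$ which correspond to points of $\{0\}\times\RR^j$. By Theorem~\ref{damon}, $Q'$ has the same $d$, $\delta$ and $c$ as $G$. In view of semicontinuity, we have to prove $d(G)\geq d(Q)$ and $\delta(G)\geq\delta(Q)$.

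For unit vectors $v$ put $\Phi(y,v,t)=(h(y+tv)-h(y-tv))/2t$. This is smooth, odd in $v$, and equal to $dh_y(v)$ at $t=0$. As~(\ref{nopair}) has no solution, its restriction to $t=0$ is a submersion along the unit sphere of $\ker dh_x$. Near this sphere $\Phi^{-1}(0)$ is therefore a manifold on which $t$ is a submersion. Lift $\partial/\partial t$ to a vector field invariant under $v\mapsto-v$, and push the sphere along it for a short time. Composing with $(y,v,t)\mapsto(y+tv,y-tv)$ gives a mapping $S^{d-1}\to D^2(h)$, with image arbitrarily near $(x,x)$, which takes the antipodal map to the transposition.

On the other hand, let $\pi$ be a linear projection onto $\ker dG_0$. Since $(G,\pi)$ is injective near $0$, normalizing $\pi(a-a')$ gives an equivariant mapping $D^2(G)\to S^{d(G)-1}$ near the origin. The Borsuk--Ulam theorem yields $d(G)\geq d$.

Suppose now that $b:=\delta(G)+1\leq\delta(Q)$. By Section~2 we have $b\leq8$, and $b\leq7$ if $d\geq3$. Apply Lemma~\ref{cleave} to a quotient of $Q$ of length $b$. Call the sum of $\delta$ over a finite set of real points its {\em length}. We obtain admissible $h_i\to h$, each having a fibre which contains a set of at least two points near $x$, of length at least $b$. At each of these points $\delta<\delta(Q)$, so they lie outside $E$. By Step~1 they form a stable multigerm, which persists under perturbation. We may therefore assume that $h_i$ avoids $E$ on a small closed ball $\Delta$ around $x$.

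Near $0$ the fibres of $G$ have length at most $\delta(G)$. By Theorem~\ref{damon}, the same bound holds for all fibres of $h|_\Delta$ other than $\{x\}$. By semicontinuity, for large $i$ no fibre of $h_i|_\Delta$ of length at least $b$ meets $\partial\Delta$.

Choose a tuple in $D^s(h_i|_\Delta)$ of length at least $b$, first with $s$ minimal and then with the sum of the values of $c$ maximal. We have $s\leq b\leq8$. Consider all tuples in $D^s(h_i|_\Delta)$ of length at least $b$ which lie in its level. They form an open subset of the level, by (M2). They also form a compact set: in a limit, points cannot collide because $s$ is minimal, and $c$ cannot jump because the sum is maximal. This contradicts (P2).

\medskip
\textbf{Step 5}: {\em reduction to four kinds of algebras.}

By Step~4 and~(\ref{codim}) we have $e(Q)>e(Q')$. Moreover $\delta\leq7$ if $d=2$, and $\delta\leq6$ if $d\geq3$. By (A), no flat deformation of $Q$ with real support lowers the total value of $e$ by exactly one.

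\textsc{Case 1} ($d=2$). The ideals in $\mm^2\subset\RR[[x,y]]$ which contain a function with non-degenerate Hessian are, up to coordinates,
\[
\begin{array}{lll}
(xy,x^a\pm y^b),&(x^2+y^2,\re(x+iy)^a),&\text{with }e=\delta,\\
(xy,x^a,y^b),&(x^2+y^2)+\mm^a,&\text{with }e=\delta+1.
\end{array}
\]
The first row is excluded because $e(Q')\geq\delta$. For $b\geq3$, the ideal $(xy,x^a,y^b)$ deforms to $(xy,x^a+ty^{b-1})$, lowering $e$ by one. The ideal $(x^2+y^2)+\mm^a$, which for $a=2$ is $\mm^2$, is the only one of its length containing a function with definite Hessian. This property is open, so we would have $Q'\cong Q$. Hence all quadratic parts in the ideal of $Q$ are multiples of $x^2$.

If $\delta=7$, then $c(Q')\geq6k+7$, so $n=6k+8$. By (A) it is enough to deform $Q$ to an algebra of length $7$ with $e=8$. There are three Hilbert functions.
\begin{itemize}
\item For $(1,2,2,2)$ the ideal is $(g)+\mm^4$, and we make the Hessian of $g$ non-degenerate.
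\item For $(1,2,3,1)$ it is $H+\mm^4$, with $H$ a hyperplane in the space of cubics. There is a quadratic form $q\neq0$ with $xq,yq\in H$. If $xq,yq,g$ is a basis of $H$, the family $(tq+g)+\mm^4$ leads to the previous case.
\item For $(1,2,2,1,1)$ it is $(x^2+ay^3+a'y^4,\,xy^2+a''y^4)+\mm^5$. Making $a\neq0$ gives the algebra $(x^2+y^3,xy^2)$, which has $e=8$.
\end{itemize}

If $\delta\leq6$, the remaining ideals are $\mm^3$, with $e=10$, and the four below. Each of the four has a deformation which lowers $e$ by one.
\[
\begin{array}{l|c|l}
\text{ideal}&e&\text{deformation}\\ \hline
(x^2)+\mm^3&7&(x^2-t^2y^2)+\mm^3\\
(x^2,y^3)&7&(x^2-t^2y^2,y^3)\\
(x^2+y^3,xy^2,y^4)&8&(x^2+y^3,xy^2+ty^3,y^4)\\
(x^2,xy^2,y^4)&9&(x^2+ty^3,xy^2,y^4)
\end{array}
\]
Only $\mm^3$ is left.

\textsc{Case 2} ($d\geq3$). The Hilbert function is $(1,d)$, $(1,d,1)$, $(1,3,1,1)$ or $(1,3,2)$. The first would give $Q'\cong Q$.

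An algebra $(1,d,1)$ is given by a quadratic form, of corank $\nu$ say, and
\[e=d(d+1)/2+1+\nu(\nu+1)/2.\]
If $\nu=0$ there is no $Q'$, and if $\nu=1$ we can lower $e$ by one. So $\nu\geq2$.

An algebra $(1,3,1,1)$ is the member $t=0$ of the flat family
\[(zx_1,\ zx_2,\ x_ix_j-a_{ij}z^2(z-t),\ z^3(z-t)).\]
It has $e=8+\nu(\nu+1)/2$, where $\nu$ is the corank of $(a_{ij})$. For $t\neq0$ we get a reduced point and an algebra $(1,3,1)$ with the same $\nu$. This lowers $e$ by one.

An algebra $(1,3,2)$ is given by the pencil of conics dual to $\mm^2$, and $e$ is $7$ plus the codimension of its orbit. For a generic pencil there is no $Q'$. The pencil $\pen{z^2,x^2+y^2}$ gives the ideal $(xz,yz,xy,x^2-y^2,z^3)$, with $e=9$. Replacing $z^3$ by $z^2(z-t)$ gives a reduced point and an algebra $(1,3,1)$ with $e=8$. The families in Section~2 exclude all other pencils except $\pen{xy,xz}$ and $\pen{x^2-y^2,xy}$.

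\medskip
\textbf{Step 6}: {\em the remaining algebras contradict} (B).

Put $m:=c(Q)-n\geq1$. Choose coordinates in which $x=0$ and $h(w,v)=(H(w,v),v)$, with $w\in\RR^d$, $v\in\RR^{n-d}$ and $H$ taking values in $\RR^{d+k}$. Adding to $H$ small terms which are linear in $v$ and of degree $1$ or $2$ in $w$ does not change $Q$. We choose them generically, and then add terms of high order as in Step~2. Put
\[\Sigma:=\{\partial_wH=0\},\qquad A:=\partial_w^2H:\Sigma\to\Hom(\Sym^2\RR^d,\RR^{d+k}).\]
Thus $\Sigma$ is the set of points of corank $d$, and $\ker A(y)$ is dual to $\mm^2/\mm^3$ in the local algebra at $y$.

Suppose first that $d\geq3$. Since $\dim\ker A(x)<d$, there is no $w\neq0$ with $A(x)(w\cdot\RR^d)=0$. Also $d(d+k)\leq c(Q')<n$. It follows that $\Sigma$ is a transversally defined manifold which projects immersively to the $v$-space. The added terms of degree $2$ in $w$ therefore vary $dA_x$ arbitrarily.

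Let $\Lambda\subset\Sigma$ be the set where $\dim\ker A(y)=\dim\ker A(x)$. Near $x$, this is the set where the local algebra has the Hilbert function of $Q$. It is a manifold of dimension $n-c_0$, where $c_0\leq c(Q')$ is the value of $c$ for a general algebra with this Hilbert function. Compose $y\mapsto\ker A(y)$ with a projection along orbits onto a transversal slice to the $\mathrm{GL}_d$-orbit of $\ker A(x)$. The slice has dimension $c(Q)-c_0$. In this way $\Lambda$ is identified with a submanifold of codimension $m$ of the slice, whose tangent space $T$ at the origin is generic.

\textsc{Case 1} ($(1,d,1)$ with $\nu\geq2$). The slice is $\Sym^2\RR^\nu$. Let $X$ be the intersection of $\Lambda$ with the cone $\{\pm\ell^2\}$. Off the vertex this cone is smooth and transverse to $T$, so $X$ is locally homeomorphic to the section of the cone by $T$. Thus $X\setminus\{x\}$ consists of two copies of $M\times(0,1)$, where $M\subset\RR\PP^{\nu-1}$ is the intersection of $m$ generic quadrics.

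By (C), $M$ is not empty. By (B), $X$ is then a line, so $M$ is a single point and $m=\nu-1$. But $\nu-1$ generic real quadrics have $2^{\nu-1}$ common complex zeros, and hence an even number of real ones.

\textsc{Case 2} ($\pen{xy,xz}$). Here $Q$ deforms to the osculating algebra, for which $c$ is smaller by two. So $m=1$ by (A). Let $X\subset\Lambda$ be the set where the discriminant~(\ref{slices}) has a multiple root. Identify the slice with the space of binary cubics.

As $T$ is a generic hyperplane, for each linear form $\ell\neq0$ the forms $\ell'$ with $\ell^2\ell'\in T$ make up a line. This line has a nowhere vanishing generator which depends quadratically on $\ell$. So the non-zero cubics in $T$ with a multiple root form a copy of $\RR\PP^1\times(\RR\setminus\{0\})$. The set $X\setminus\{x\}$ lies in disjoint conical neighbourhoods of these two components. By transversality it has dimension $2$ in each of them. This contradicts (B).

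\textsc{Case 3} ($\pen{x^2-y^2,xy}$). Again $m=1$, and we define $X$ in the same way. The hyperplane $T$ does not contain the $a$-plane, so $\Lambda$ has coordinates $(t,b)$, with $t$ a real linear function of $a$. On $\Lambda$ we have $|a|=O(|t|+|b|)$.

By~(\ref{slices}), if $|b|$ exceeds a fixed multiple of $|a|^2$, the discriminant has simple roots, exactly one of them real. Near $x$ this therefore holds whenever $|b|>Ct^2$, for some constant $C$. In particular $X\cap\{t=0\}=\{x\}$. For $t\neq0$ and $b=0$ there are three simple real roots, so $X$ separates the $b$-plane for each small $t\neq0$. Thus $X$ has dimension $2$ and is separated by $x$, contradicting (B).

\textsc{Case 4} ($d=2$, $Q=\RR[[w_1,w_2]]/\mm^3$). The ideal needs four generators, so $k\geq2$. It deforms to $(tw_1^2+w_2^3,w_1w_2^2,w_2^4)$, which has $e=8$. Hence $m=1$ and $n=5k+9$. Then $\Sigma$ is a manifold of dimension $3k+5$, and the target of $A$ has dimension $3k+6$.

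We have $A(x)=0$. The differential $dA_x$ is injective on the $w$-plane, and can be varied arbitrarily on a complement. So $A$ embeds $\Sigma$ as a hypersurface whose tangent hyperplane $\ker\beta$ is generic among the hyperplanes containing a fixed plane. For given $\ell\neq0$, the vanishing of $\beta$ on $\ell^2\otimes\RR^{k+2}$ imposes at least $k\geq2$ conditions on such $\beta$. Since $[\ell]$ varies in $\RR\PP^1$, for generic $\beta$ this happens for no $\ell$.

Hence $\ker\beta$ is transverse to the cone $\{\ell^2\otimes u\}$ off its vertex. The preimage $X$ of this cone under $A$ is locally a cone over an $S^k$-bundle over $\RR\PP^1$, so $x$ is an isolated non-manifold point of $X$. But $X$ is the closure of the set of points of corank $2$ at which the quadratic parts of the ideal span the line of a square. This is a property of the complexified algebra, and we contradict (B).

\medskip
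So no admissible germ lies in $E$. By Step~1 all admissible multigerms are stable, which is the required contradiction.
\end{proof}

\end{document}
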